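# Computational optimality of the design conditions for Lasso and Dantzig estimators

Claude

*Autonomous unpublished manuscript*

**Abstract:** Lasso and Dantzig estimators find the signs of an $s$-sparse vector when the design has small coherence or balanced sparse eigenvalues. Exhaustive search needs much less. We prove, under the randomized exponential time hypothesis, that the stronger conditions are needed by every polynomial-time estimator, even without noise. Both estimators succeed when $\phi_{\max}(m)/\phi_{\min}(s+m)<1+4m/s$. We show that this is the exact computational threshold for $m=s/2$, and that it is exact up to an additive $s/(4m)$ when $m$ is a multiple of $s$. Recovery is also hard on identifiable designs with coherence $(1+\varepsilon)/s$, and on designs with restricted isometry constant $\delta_{2s}\le0.745$, whereas $l_1$ minimization works for $\delta_{2s}<0.707$.

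## 1. Introduction

The case for the Lasso [25] and the Dantzig estimator [7] rests on an exchange: a search over all subsets is replaced by a convex program, and in return more is assumed about the design. Lounici [21] proved sup-norm bounds and sign recovery for both estimators when the mutual coherence is below $1/(7s)$, where $s$ is the sparsity. Other analyses bound a ratio of sparse eigenvalues [2; 28] or a restricted isometry constant [5; 7]. Subset search only requires the smallest eigenvalue of order $2s$ to stay away from zero. It is natural to ask whether a better algorithm could avoid this exchange.

The usual sharpness results do not settle the question. The examples of Davies and Gribonval [10] and of Cai and Zhang [5] defeat $l_1$ minimization, but do not exclude other algorithms. The example of Cai, Wang and Xu [4] for the coherence is not identifiable, so it defeats subset search as well.

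Computational lower bounds have mostly concerned other regimes. Sparse approximation is hard for general designs [12; 24], and Çivril [8] gave conditional bounds for designs of small coherence. Zhang, Wainwright and Jordan [29] treated prediction by sparse estimators on ill-conditioned designs. There are also reductions from lattice problems [14] and from a conjecture on negatively spiked sparse PCA [3; 19]. The closest question is the conjecture of Axiotis and Sviridenko [1] on sparse least squares, which we discuss in Section 3. To our knowledge, no standard worst-case hypothesis was known to imply hardness of noiseless recovery under $\delta_{2s}\le\delta$ for a constant $\delta<1$.

We prove such a result, with constants that match or nearly match those of $l_1$ methods. Theorem 2, our main result, shows that just beyond the range of the Lasso and Dantzig estimators no polynomial-time method has a smaller worst-case sup-norm error than a constant estimator. Subset search still finds all the signs there.

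The proof turns a Boolean formula into a variety over a finite field that contains exactly one subspace of half the ambient dimension. A Fourier-type matrix then turns this subspace into a sparse vector. The main difficulty is to show that the resulting design has no other nearly singular sparse direction.

Several ingredients are borrowed. Subgroups give sparse relations between spikes and sinusoids, as in Donoho and Huo [11]. Lemma 2 adapts Gowers' proof of the Balog–Szemerédi theorem [13] and Ruzsa's covering argument. Grouping variables and guessing a histogram follows Cygan et al. [9], and equations (9) are a form of Freivalds' test. The use of a negative spike is inspired by [3; 19].

Section 2 gives the model and the main results. Section 3 treats sparse least squares and the certification of a design. The proofs are collected in Section 4.

## 2. Model and Results

We observe
$$Y=X\theta^*+W,$$
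where $X$ is a deterministic $n\times M$ matrix and $W\sim\mathcal N(0,\sigma^2I_n)$ with $\sigma\ge0$. The Gram matrix $\Psi=X^TX/n$ has unit diagonal. Let $M(\theta)$ be the number of non-zero components of $\theta$ and let $|\cdot|_p$ be the $l_p$ norm. Put
$$\mu=\max_{i\ne j}|\Psi_{ij}|,\qquad \phi_{\min}(m)=\min_{1\le M(v)\le m}\frac{v^T\Psi v}{|v|_2^2},\qquad \phi_{\max}(m)=\max_{1\le M(v)\le m}\frac{v^T\Psi v}{|v|_2^2}.$$

For $r>0$, a Lasso estimator minimizes $|Y-X\theta|_2^2/n+2r|\theta|_1$. A Dantzig estimator minimizes $|\theta|_1$ subject to $|X^T(Y-X\theta)/n|_\infty\le r$. We write $\hat\Theta$ for the set of all estimators of either kind.

**Assumption 1.** *For some integer $m\ge1$,*
$$\frac{\phi_{\max}(m)}{\phi_{\min}(s+m)}<1+\frac{4m}{s}.$$

Under this assumption we can fix $c_0>1$ such that
$$\kappa=\phi_{\min}(s+m)-\frac{c_0^2s}{4m}\big(\phi_{\max}(m)-\phi_{\min}(s+m)\big)>0 .$$

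**Theorem 1.** *Let Assumption 1 hold and let $M(\theta^*)\le s$. Take $A>\sqrt2$ and $r>0$ with $r\ge\frac{c_0+1}{c_0-1}A\sigma\sqrt{(\log M)/n}$. Then, with probability at least $1-M^{1-A^2/2}$,*
$$\sup_{\hat\theta\in\hat\Theta}|\hat\theta-\theta^*|_\infty\le\frac{2(1+c_0)\sqrt s\,r}{\kappa}.$$

If the non-zero components exceed twice this bound in absolute value, thresholding recovers every sign. Theorem 1 is essentially known, cf. [5; 28]. We include it to fix the constant in Assumption 1.

Our lower bounds rely on the exponential time hypothesis [16; 17] for randomized algorithms.

**Assumption 2.** *There is $\delta>0$ such that no bounded-error randomized algorithm decides the satisfiability of 3-CNF formulas on $\nu$ variables in time $O(2^{\delta\nu})$.*

Call a class of pairs $(X,s)$ *hard* if no randomized polynomial-time algorithm has the following property. For every $(X,s)$ in the class and every $\theta^*\in\{0,1\}^M$ with $M(\theta^*)=s$, given $X$, $s$ and $X\theta^*$, it returns $\hat\theta$ with
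$$\mathbb P\big(|\hat\theta-\theta^*|_\infty<1/2\big)\ge1/M .$$
Our designs are rational up to the common factor that normalizes the columns, and this factor is omitted from the input.

The constant vector $(1/2,\dots,1/2)$ has error exactly $1/2$. Hardness therefore excludes any non-trivial sup-norm bound, and in particular sign recovery. It carries over to every $\sigma>0$, since an algorithm can add noise to its input. The output is not required to be sparse.

**Theorem 2.** *Let Assumption 2 hold. Fix $\varepsilon>0$ and integers $\tau\ge1$, $t\ge2$. Each of the following conditions defines a hard class.*

*(a) The sparsity $s$ is even, and*
$$\mu\le\frac{1+\varepsilon}{s},\qquad \phi_{\min}(2s)\ge\frac13,\qquad \frac{\phi_{\max}(s/2)}{\phi_{\min}(3s/2)}\le3+\varepsilon .$$

*(b)* $\displaystyle\ \frac{\phi_{\max}(\tau s)}{\phi_{\min}(s+\tau s)}\le1+4\tau+\frac1{4\tau}.$

*(c)* $\displaystyle\ \frac{\phi_{\max}(ts)}{\phi_{\min}(ts)}\le\kappa_t+1+\varepsilon$*, where $\kappa_t=(\sqrt t+\sqrt{t-1})^2$.*

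For $m=s/2$, Assumption 1 asks for a ratio below $3$. Thus Theorem 1 and part (a) locate the computational threshold exactly, and both the Lasso and the Dantzig estimator attain it.

After the best rescaling of $X$, the restricted isometry constant of order $ts$ is
$$\delta_{ts}=\frac{\phi_{\max}(ts)-\phi_{\min}(ts)}{\phi_{\max}(ts)+\phi_{\min}(ts)}.$$
The condition $\delta_{ts}<\sqrt{1-1/t}$ of [5] says that the ratio in (c) is below $\kappa_t$. The results compare as follows.

| Quantity | $l_1$ methods succeed below | Recovery is hard at |
|---|---|---|
| $\phi_{\max}(s/2)/\phi_{\min}(3s/2)$ | $3$ | $3+\varepsilon$ |
| $\phi_{\max}(\tau s)/\phi_{\min}(s+\tau s)$ | $1+4\tau$ | $1+4\tau+1/(4\tau)$ |
| $\phi_{\max}(ts)/\phi_{\min}(ts)$ | $\kappa_t$, by [5] | $\kappa_t+1+\varepsilon$ |
| $\delta_{2s}$ | $1/\sqrt2\approx0.707$, by [5] | $0.745$ |
| $s\mu$, given $\phi_{\min}(2s)\ge1/3$ | $1/2$, by [4] | $1+\varepsilon$ |

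The obstruction is purely computational. Consider least squares over the binary vectors with $s$ ones. At most $M^{2j}$ of them lie at Hamming distance $2j$ from $\theta^*$. Each fits at least as well as $\theta^*$ with probability at most $\exp(-jn\phi_{\min}(2s)/(4\sigma^2))$. The search therefore returns $\theta^*$ with probability at least $1-2M^{-2}$ as soon as
$$\sigma^2(\log M)/n\le\phi_{\min}(2s)/16 .$$
In each class of Theorem 2, $\phi_{\min}(2s)$ is bounded below by a positive constant.

Theorem 2 concerns worst-case designs. It rules out polynomial time, but does not give an exponential lower bound. We do not close the gaps in the last four rows of the table.

## 3. Sparse least squares and certification of the design

Axiotis and Sviridenko [1] match the best $s$-sparse least squares fit using a number of components proportional to $s$ times the restricted condition number. They conjectured that this linear dependence is necessary in polynomial time. A lower bound for that optimization problem has been announced under a form of the small-set expansion hypothesis [20]. We obtain linear dependence from Assumption 2, with an explicit constant and in a model that fits exactly.

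**Corollary 1.** *Let Assumption 2 hold and fix an integer $t\ge2$. Consider inputs with $Y=X\theta^*$, $M(\theta^*)=s$ and $\phi_{\max}(ts)\le4t\,\phi_{\min}(ts)$. No randomized polynomial-time algorithm finds, on every such input and with probability at least $1/2$, a vector $\hat\theta$ with*
$$M(\hat\theta)\le(t-1)s,\qquad |Y-X\hat\theta|_2^2/n<1/(16t).$$

Indeed, $\phi_{\min}(ts)\ge1/(4t)$, so such a vector satisfies $|\hat\theta-\theta^*|_2<1/2$. Since $\kappa_t+1<4t$, Theorem 2(c) applies.

The same construction shows that a nearly perfect design cannot be told apart from a non-identifiable one.

**Theorem 3.** *Let Assumption 2 hold, and fix $K\ge1$ and $0<\varepsilon<1$. No bounded-error polynomial-time algorithm distinguishes the pairs $(X,s)$ with $\phi_{\min}(s)=0$ from those with*
$$1-\varepsilon\le\phi_{\min}(Ks)\le\phi_{\max}(Ks)\le1+\varepsilon .$$

Earlier results with large gaps assume hardness of small-set expansion [23] or of planted subgraph problems [18; 26]. Weed [27] proved NP-hardness for a smaller gap.

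## 4. Proofs

Lemmas 1–4 build a design from a system of polynomial equations. Lemmas 5–7 build that system from a formula.

Let $q\ge13$ be prime and let $d\ge2$. Put
$$N=q^d,\qquad h=\frac{N-1}{q-1},\qquad \beta=\frac{N/q-1}{N-1}\le\frac1q .$$
A *point* is a one-dimensional subspace of $\mathbb F_q^{2d}$, and $\mathcal P$ is the set of all points. Orthogonality refers to the standard bilinear form. If $V\subset\mathbb F_q^{2d}$ is stable under scalars, $[V]$ denotes the set of points that it contains. A subspace of dimension $d$ has $h$ points, and each of its hyperplanes has $\beta h$ points.

Define a real symmetric matrix indexed by $\mathcal P$:
$$U_{x\xi}=\frac{\mathbf 1\{x\perp\xi\}-\beta}{(1-\beta)h}.$$
Its entries equal $1/h$ on orthogonal pairs. The others are negative, with absolute value at most $1/((q-1)h)$.

**Lemma 1.** *We have $U^2=I$, and $U\mathbf 1_{[H]}=\mathbf 1_{[H^\perp]}$ for every subspace $H$ of dimension $d$.*

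*Proof.* A point of $H^\perp$ is orthogonal to all $h$ points of $H$. Any other point is orthogonal to exactly $\beta h$ of them. This gives the second claim.

The number of points orthogonal to one given point, or to two distinct given points, does not depend on the choice of these points. Hence $U^2=\lambda I+\lambda'\mathbf 1\mathbf 1^T$ for some $\lambda,\lambda'$. Since $U^2\mathbf 1_{[H]}=\mathbf 1_{[H]}$, we get $\lambda'=0$ and $\lambda=1$. $\square$

For $T,T'\subset\mathcal P$, let $e(T,T')$ be the number of orthogonal pairs in $T\times T'$. It is essential that the constant $\gamma$ below does not depend on $q$.

**Lemma 2.** *Let $K\ge1$, $0<\varepsilon<1$ and $\gamma=\varepsilon/(4K)$. The following holds for $q\ge q_0(K,\varepsilon)$ and every $d$. If $|T|,|T'|\le Kh$ and $e(T,T')\ge\varepsilon h^2$, then some subspace $H$ of dimension $d$ satisfies $|T\cap[H]|\ge\gamma h$.*

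*Proof.* Put $\eta=\varepsilon^4/(64K^7)$ and assume $q\ge2K/\eta$. Let $D$ consist of $0$ and the vectors orthogonal to at least $\eta h$ points of $T'$. On $[D]$ the vector $U\mathbf 1_{T'}$ is at least $\eta-K\beta\ge\eta/2$. By Lemma 1, its squared norm is at most $Kh$. Thus $|[D]|\le4Kh/\eta^2$, and
$$|D|\le4KN/\eta^2. \tag{1}$$

Call a quadruple in $T^4$ *bad* if fewer than $\eta h$ points of $T'$ are orthogonal to all its entries. For $\xi\in T'$, let $T_\xi$ be the set of points of $T$ orthogonal to $\xi$, and let $b_\xi$ count the bad quadruples in $T_\xi^4$. Double counting and convexity give
$$\sum_\xi b_\xi\le\eta K^4h^5,\qquad \sum_\xi|T_\xi|^4\ge\varepsilon^4h^5/K^3 .$$
Hence some $\xi$ satisfies $|T_\xi|^4-32b_\xi\ge\varepsilon^4h^4/(2K^4)$. The set $B=T_\xi$ has at least $2\gamma h$ points, and at most a fraction $1/32$ of its quadruples are bad.

Let $A$ be the set of $x\in B$ such that at most a fraction $1/16$ of the quadruples in $\{x\}\times B^3$ are bad. By Markov's inequality, $|A|\ge|B|/2\ge\gamma h$. For each $x\in A$, at least a fraction $15/16$ of the $y\in B$ share $\eta h$ or more orthogonal points of $T'$ with $x$. This is because a pair without that property has only bad extensions.

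Let $\tilde A$ be the set of all vectors lying on points of $A$, including $0$. Let $\tilde B$ be the set of non-zero vectors lying on points of $B$. Both sets have at least $\gamma N$ elements. Write $j\tilde A$ for the $j$-fold sumset.

Fix $z=a_1+\dots+a_4\in4\tilde A$, and draw $y_1,\dots,y_4$ independently and uniformly from $\tilde B$. With probability at least $1-4/16-1/32>1/2$, the five vectors
$$a_1-y_1,\quad a_2-y_2,\quad a_3-y_3,\quad a_4-y_4,\quad y_1+y_2+y_3+y_4$$
all belong to $D$. Their sum is $z$, and distinct draws give distinct quintuples. By (1),
$$|4\tilde A|\le2|D|^5/|\tilde B|^4\le CN,$$
where $C\ge1$ depends only on $K$ and $\varepsilon$.

Assume also $q>C/\gamma$. If there were $z\in3\tilde A\setminus2\tilde A$, the $q$ sets $\lambda z+\tilde A$, $\lambda\in\mathbb F_q$, would be disjoint subsets of $4\tilde A$, because $\tilde A$ is stable under scalars. This would give $q\gamma N\le CN$, which is false. So $3\tilde A=2\tilde A$, and $H=2\tilde A$ is a subspace containing $\tilde A$. Finally,
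$$N/q<\gamma N\le|H|\le CN<qN,$$
so $\dim H=d$. $\square$

A *system* is a list of homogeneous polynomials on $\mathbb F_q^{2d}$ with degrees between $1$ and $11$. Let $V$ be their common zero set. A *solution* of the system is a subspace of dimension $d$ contained in $V$.

We now attach a design to a system. Put $s=2h$, and index the columns by the disjoint union of $[V]$ and $\mathcal P$. Write $v=(v',v'')$ accordingly, and extend $v'$ by zero to $\mathcal P$. Define
$$X_0v=Uv'-v''.$$
For $a=1/g$, where $g$ is a positive integer, obtain $X_a$ from $X_0$ by appending $gs$ rows whose entries all equal $1/(gs)$. For these values of $a$, and for $a=0$, Lemma 1 gives
$$|X_av|_2^2=|v|_2^2-2v'^TUv''+\frac as\Big(\sum_jv_j\Big)^2. \tag{2}$$
All columns have the same norm. The normalized design has Gram matrix $\Psi=X_a^TX_a/(1+a/s)$.

If $H$ is a solution, then $\theta^*=(\mathbf 1_{[H]},\mathbf 1_{[H^\perp]})$ has $s$ ones, and
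$$X_a\theta^*=(0,\dots,0,a,\dots,a)^T. \tag{3}$$
The right-hand side can be written down without knowing $H$. Put
$$\alpha_1=\sum_{x\in[H]}v'_x,\qquad \alpha_2=\sum_{\xi\in[H^\perp]}v''_\xi,\qquad Q_a(v)=|v|_2^2-\frac4s\alpha_1\alpha_2+\frac as\Big(\sum_jv_j\Big)^2 .$$

**Lemma 3.** *Let $K\ge1$, $0<\varepsilon<1$ and $q\ge q_1(K,\varepsilon)$. If the system has exactly one solution $H$, then*
$$\big|\,|X_av|_2^2-Q_a(v)\big|\le\varepsilon|v|_2^2\qquad\text{whenever }M(v)\le Ks .$$
*If it has no solution, the same holds with $\alpha_1=\alpha_2=0$.*

*Proof.* Let $T$ and $T'$ be the supports of $v'$ and $v''$. Each has at most $2Kh$ points. We first show that
$$e(T\setminus[H],T')<\varepsilon^2h^2/2 .$$
Otherwise Lemma 2 gives a subspace $H'$ of dimension $d$ that contains at least $\gamma h$ points of $T\setminus[H]$, with $\gamma$ independent of $q$. Each polynomial of the system then vanishes on a fraction at least $\gamma$ of $H'$. For $q>11/\gamma$, the Schwartz–Zippel lemma shows that it vanishes on all of $H'$. Thus $H'$ is a solution different from $H$, a contradiction.

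We also have
$$e([H],T'\setminus[H^\perp])\le\beta h|T'|\le2Kh^2/q .$$
Let $E$ be the restriction of $U-h^{-1}\mathbf 1_{[H]}\mathbf 1_{[H^\perp]}^T$ to $T\times T'$. Its squared Frobenius norm is at most
$$\frac{\varepsilon^2}2+\frac{2K}q+\frac{4K^2}{(q-1)^2}\le\varepsilon^2$$
for large $q$. By (2), the difference to be bounded is $2|v'^TEv''|\le\varepsilon|v|_2^2$. When there is no solution, use the same argument with $[H]$ and $[H^\perp]$ replaced by the empty set. $\square$

**Lemma 4.** *Let $a>0$.*

*(i) If $M(v)\le\tau s$ and $a\tau\ge\min(1,\tau)$, then $Q_a(v)\le(1+a\tau)|v|_2^2$.*

*(ii) Let $t>1$, and let $\lambda$ be the smaller root of $\lambda^2-(1+at)\lambda+a=0$. If $M(v)\le ts$ and $1-\lambda+at\ge2a$, then $Q_a(v)\ge\lambda|v|_2^2$. The condition on $\lambda$ always holds for $t\ge2$.*

*Proof.* Let $ps$ be the number of non-zero components of $v$ on the support of $\theta^*$, so $p\le1$. Put $\alpha=\alpha_1+\alpha_2$, and let $\alpha_3$ be the sum of the remaining components. We use the convention $0/0=0$.

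(i) If $\alpha_1\alpha_2\ge0$, the claim follows from the Cauchy–Schwarz inequality. Otherwise,
$$s|v|_2^2\ge\frac{(|\alpha_1|+|\alpha_2|)^2}{p}+\frac{\alpha_3^2}{\tau-p}\ge\frac{-4\alpha_1\alpha_2}{p}+\frac{(\alpha+\alpha_3)^2}{\tau}.$$
Multiply by $a\tau$ and use $a\tau\ge p$.

(ii) Since $4\alpha_1\alpha_2\le\alpha^2$, it is enough to show
$$\alpha^2-a(\alpha+\alpha_3)^2\le(1-\lambda)s|v|_2^2 .$$
Put $u=(\alpha/\sqrt p,\ \alpha_3/\sqrt{t-p})^T$ and $w=(\sqrt p,\sqrt{t-p})^T$. Then $|u|_2^2\le s|v|_2^2$, and the left-hand side equals $u^T(\operatorname{diag}(p,0)-aww^T)u$. This matrix has characteristic polynomial
$$f_p(\zeta)=\zeta^2-(p-at)\zeta-ap(t-p).$$
Take $\zeta=1-\lambda$, which is positive because $t>1$. We have $f_1(\zeta)=0$, and $\partial_pf_p(\zeta)=2ap-\zeta-at\le0$ for $p\le1$. Thus $f_p(\zeta)\ge0$. As $f_p(0)\le0$, both eigenvalues are at most $\zeta$. $\square$

The next lemma will force every solution of our systems to come from a permutation. Sharper bounds for dependent product tensors are given in [22].

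**Lemma 5.** *Let $(f_i,f_i')_{i\le k}$ and $(g_i,g_i')_{i\le k}$ be two lists of pairs of linear forms on a vector space over $\mathbb F_q$. Suppose that no pair occurs in both lists, and that*
$$\sum_if_i^{\,b}(f_i')^{b'}=\sum_ig_i^{\,b}(g_i')^{b'}\qquad\text{for all }b,b'\ge0\text{ with }b+b'\le11 .$$
*Then all these forms together span a space of dimension at most $4k/5$.*

*Proof.* We begin with a claim valid over any field. Let $p_i$, $i\in I$, be non-zero and pairwise non-proportional vectors. If $\sum_in_ip_i^{\otimes11}=0$ with all $n_i\neq0$, then their rank is at most $|I|/5$.

Suppose not, and choose $F\subset I$ maximizing $|F|-5\operatorname{rank}(F)$. The maximum is non-negative, so $F\ne I$. By maximality, no $p_i$ with $i\notin F$ lies in the span of $F$. Also by maximality, every $J\subset I\setminus F$ satisfies
$$|J|\le5\big(\operatorname{rank}(F\cup J)-\operatorname{rank}(F)\big)\le5\operatorname{rank}(J).$$
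By the Rado–Horn theorem [15], this condition implies that $I\setminus F$ is a union of five linearly independent sets.

Fix $i\notin F$. Any independent set $J$ not containing $i$ can be covered by two sets whose spans avoid $p_i$. Indeed, if $p_i$ is in the span of $J$, its expansion has non-zero coefficients at two indices $j,j'$, and we take $J\setminus\{j\}$ and $J\setminus\{j'\}$. Together with $F$, we have covered $I\setminus\{i\}$ by eleven such sets. For each of them, choose a linear functional that vanishes on it but not at $p_i$. The tensor product of these functionals kills every term of $\sum_jn_jp_j^{\otimes11}$ except the $i$-th. This contradiction proves the claim.

Now collect equal pairs in the two lists. We obtain distinct pairs $(\ell_i,\ell_i')$ with signed multiplicities $n_i\neq0$, where $\sum|n_i|=2k$. A pair with $q\mid n_i$ contributes at most $2\le2|n_i|/5$ to the dimension. Let $I$ index the other pairs.

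Since $q>11$, the assumed identities are identities of polynomials. So, for every $\lambda$ in the algebraic closure of $\mathbb F_q$ and a new variable $u$,
$$\sum_{i\in I}n_i(u+\ell_i+\lambda\ell_i')^{11}=0 .$$
Polarization gives the corresponding identity of tensors. For all but finitely many $\lambda$, these forms are pairwise non-proportional. The claim then bounds the rank of the forms $\ell_i+\lambda\ell_i'$ by $|I|/5$. Using two values of $\lambda$, the pairs in $I$ contribute at most $2|I|/5$. The total is at most $\frac25\sum|n_i|=4k/5$. $\square$

To make the permutation unique, we arrange that it acts on distinct objects. Let $I$ and $\Omega$ be finite sets with $|\Omega|\ge2$. A *guess* consists of a partition of $I$ into groups and a map $\omega:I\to\Omega$ that is injective on each group. It is *correct* for $\omega^*:I\to\Omega$ if $\omega(G)=\omega^*(G)$ for every group $G$.

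**Lemma 6.** *For fixed $\Omega$, one can sample a guess in time polynomial in $|I|$ so that, for every fixed $\omega^*$, it is correct with probability at least*
$$c_\Omega\,(C\log_2|\Omega|)^{-|I|}.$$
*Here $c_\Omega>0$, and $C$ is an absolute constant.*

*Proof.* Put $l=|I|$ and $S=|\Omega|$. Split each fibre of $\omega^*$ into pieces whose sizes are distinct powers of two. Call a power of two $g$ a *level* if $l/S^2\le g\le l$. The number $J$ of levels is at most $2\log_2S+1$.

For a level $g$, let $I_g$ be the union of the pieces of size $g$, and let $\Omega_g=\omega^*(I_g)$. Each element of $\Omega_g$ occurs exactly $g$ times on $I_g$. The remaining set $I_0$ has at most $2l/S$ elements.

We choose uniformly at random the part containing each index, the sets $\Omega_g$, and the values of $\omega^*$ on $I_0$. All these choices are right with probability at least
$$(J+1)^{-l}\,2^{-SJ}\,S^{-2l/S}\ge2^{-SJ}\big(e(J+1)\big)^{-l}.$$
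The indices in $I_0$ become singleton groups. We split each $I_g$ uniformly at random into $g$ ordered groups of size $w=|\Omega_g|$, and let $\omega$ map each group bijectively onto $\Omega_g$. If the sizes are inconsistent, we return an arbitrary guess.

When the first choices are right, the groups at level $g$ are all correct with probability
$$\frac{(g!)^w(w!)^g}{(gw)!}\ge e^{-2gw}.$$
The product over the levels is at least $e^{-2l}$. $\square$

**Lemma 7.** *Fix integers $B,k\ge1$ and a prime $q\ge13$. Consider 3-CNF formulas on $kL$ variables, $L\ge2^k$, in which each variable occurs in at most $B$ clauses. A randomized polynomial-time procedure maps such a formula to a system with $d=2L$, with the following properties.*

*(i) Any solution of the system yields a satisfying assignment in polynomial time.*

*(ii) If there is exactly one satisfying assignment, the system has exactly one solution with probability at least $c_{B,k}(CBk^2)^{-L}$. Here $c_{B,k}>0$, and $C$ is an absolute constant.*

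*Proof.* Divide the variables into $L$ blocks of size $k$. An assignment is then a sequence $w_1,\dots,w_L$ in $\mathcal C=\{1,\dots,2^k\}$. Attach each clause to a block containing one of its variables.

Put $D=2kB$. List the blocks involved in the clauses attached to $j$ as $g_0(j)=j,g_1(j),\dots,g_D(j)$, with repetitions if needed. The *type* of $j$ under $w$ is
$$(w_{g_0(j)},\dots,w_{g_D(j)})\in\Omega=\mathcal C^{D+1}.$$
We can compute sets $R_j\subset\Omega$ such that $w$ satisfies the formula if and only if the type of each $j$ belongs to $R_j$.

Partition the indices $j$ according to $R_j$, and apply Lemma 6 independently in each class. The number of classes is bounded in terms of $B$ and $k$, and $\log_2|\Omega|\le3Bk^2$. We obtain groups and types $\omega_j=(\omega_j(0),\dots,\omega_j(D))$. For any fixed assignment, this guess is correct for its types with the probability stated in (ii).

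If some $\omega_j\notin R_j$, we return the system of all coordinate functions, which has no solution. Otherwise we use coordinates $x,y,z,u\in\mathbb F_q^L$ and the following equations:
$$\sum_jy_j^{\,b}z_j^{\,b'}=\sum_jx_j^{\,b}u_{\omega_j(0)}^{\,b'}\qquad(1\le b+b'\le11), \tag{4}$$
together with the equations (8) and (9) below.

We first determine the solutions of (4). Let $H$ be one, and regard the coordinates as linear forms on $H$. Cancel equal pairs, one at a time, between the lists
$$(y_j,z_j)_{j\le L}\qquad\text{and}\qquad(x_j,u_{\omega_j(0)})_{j\le L}. \tag{5}$$
Suppose that $l$ pairs remain in each list when no more can be cancelled. The dual of $H$ is spanned by the $L$ coordinates of $u$, the $L-l$ cancelled coordinates of $x$, and the forms in the remaining pairs. By Lemma 5,
$$2L=\dim H\le L+(L-l)+4l/5 . \tag{6}$$
Hence $l=0$, and the $2L$ coordinates of $(x,u)$ are independent. So, for some permutation $\pi$, the subspace $H$ equals
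$$H_\pi=\big\{(x,y,z,u):\ y_j=x_{\pi(j)},\ \ z_j=u_{\omega_{\pi(j)}(0)}\ \text{ for all }j\big\}. \tag{7}$$
Conversely, every $H_\pi$ solves (4), and $\pi$ can be read from $H_\pi$.

The remaining equations are
$$\sum_{j\in G}y_j=\sum_{j\in G}x_j\qquad\text{for every group }G, \tag{8}$$
$$\sum_jy_jz_{g_i(j)}=\sum_jx_ju_{\omega_j(i)}\qquad(1\le i\le D). \tag{9}$$
The subspace $H_\pi$ satisfies (8) if and only if $\pi$ preserves every group. Comparing the coefficients of $x_{\pi(j)}$, it satisfies (9) if and only if
$$\omega_{\pi(g_i(j))}(0)=\omega_{\pi(j)}(i)\qquad\text{for all }i,j .$$
This says that the assignment $w_j=\omega_{\pi(j)}(0)$ has type $\omega_{\pi(j)}$ at $j$. Since $\omega_{\pi(j)}\in R_{\pi(j)}=R_j$, this assignment satisfies the formula. This proves (i).

Suppose now that the satisfying assignment is unique, that its types are $\omega_j^*$, and that the guess is correct. The solutions then correspond exactly to the group-preserving permutations with $\omega_{\pi(j)}=\omega_j^*$ for all $j$. There is exactly one, because $\omega$ is injective on each group. This proves (ii). $\square$

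**Proof of Theorem 1.** Put $r_0=A\sigma\sqrt{(\log M)/n}$. With the stated probability, $|X^TW/n|_\infty\le r_0$. We work on this event, and set $\Delta=\hat\theta-\theta^*$.

Both estimators satisfy the Dantzig constraint, so $|\Psi\Delta|_\infty\le2r$. Comparing the objective at $\hat\theta$ and at $\theta^*$ gives
$$|\Delta_{J^c}|_1\le\frac{r+r_0}{r-r_0}|\Delta_J|_1\le c_0|\Delta_J|_1,$$
where $J$ is the support of $\theta^*$. The inequality persists when $J$ indexes the $s$ components of $\Delta$ of largest absolute value. We make this choice of $J$.

Put $b=|\Delta_{J^c}|_1/m$. Let $u$ be the restriction of $\Delta$ to $J$ and to the $m'\le m$ other indices where $|\Delta_j|>b$. Then $|\Delta-u|_\infty\le b$ and $|\Delta-u|_1\le(m-m')b$.

As in [5], the vertices of the polytope defined by these two bounds have at most $m-m'$ non-zero components. Hence $\Delta-u=\mathbb Ev$ for a random vector $v$ whose support is disjoint from that of $u$, with
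$$M(v)\le m-m',\qquad |v|_2^2\le mb^2\le c_0^2s|u|_2^2/m .$$
Therefore
$$u^T\Psi\Delta=\mathbb E\big[(u+v/2)^T\Psi(u+v/2)\big]-\tfrac14\mathbb E\big[v^T\Psi v\big]\ge\kappa|u|_2^2 .$$
The left-hand side is at most $2r|u|_1\le2(1+c_0)\sqrt s\,r|u|_2$. Since $|\Delta|_\infty\le|u|_2$, the result follows. $\square$

**Proof of Theorem 2.** We first show that, for a suitable $a$ and a large fixed prime $q$, every system with exactly one solution gives a design in the required class. By Lemma 3, it suffices to bound the sparse eigenvalues of $Q_a$. The normalization does not affect ratios, and $1+a/s\to1$ as $q\to\infty$.

(a) Take $a=1$. By (2), the off-diagonal entries of $X_1^TX_1$ have absolute value at most $(1+2/(q-1))/s$. Lemma 4 gives the upper bound $3/2$ at order $s/2$, the lower bound $1/2$ at order $3s/2$, and the lower bound $(3-\sqrt5)/2>1/3$ at order $2s$.

(b) Take $a=1/\tau$. Lemma 4 gives the upper bound $2$ at order $\tau s$, and a lower bound $\lambda$ at order $(1+\tau)s$ with
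$$2/\lambda=1+2\tau+\sqrt{1+4\tau^2}<1+4\tau+1/(4\tau).$$

(c) Take $a=1/t$. The bounds at order $ts$ are $2$ and $1-\sqrt{1-1/t}$. Their ratio is $2t+2\sqrt{t^2-t}=\kappa_t+1$.

Fix such $a$ and $q$, and suppose that the class is not hard. Let a formula on $\nu$ variables have at most one satisfying assignment, with each variable in at most $B$ clauses. Fix $k$. By adding variables forced by unit clauses, we may assume $\nu=kL$.

In one trial, we sample the system of Lemma 7 and build $X_a$. We run the estimator on the response (3), stopping it at its time bound. We then round its output to a binary vector and test whether the span of the selected points of $[V]$ is a solution. If it is, Lemma 7(i) gives a satisfying assignment.

Since $M\le2q^{4L}$, a trial takes time $O(q^{bL})$ for a constant $b$ independent of $B$ and $k$. If the formula is satisfiable, a trial succeeds with probability at least $c_{B,k}(CBk^2)^{-L}/(2q^{4L})$. Repeating the trial decides satisfiability with bounded error in time
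$$O\Big(\big(CBk^2q^{b+4}\big)^{\nu/k}\Big).$$
For every $B$ and $\delta>0$, this is $O(2^{\delta\nu})$ once $k$ is large enough. This contradicts Lemma 8 below. $\square$

**Proof of Theorem 3.** Take $a=0$ and $q\ge q_1(K,\varepsilon)$, and use the same reduction. If the formula is unsatisfiable, no sampled system has a solution. Lemma 3 then places every sampled design in the second class of the theorem. If the formula has a unique satisfying assignment, then with the probability in Lemma 7(ii) the system has a solution, and (3) gives $\phi_{\min}(s)=0$.

Reduce the error of the distinguishing algorithm to $2^{-2\nu}$ by majority voting. Accept the formula if some trial reports $\phi_{\min}(s)=0$. The running time is bounded as before, which contradicts Lemma 8. $\square$

The last lemma combines two published results. By [6], if 3-CNF formulas with at most one satisfying assignment can be decided in randomized time $O(2^{\delta\nu})$ for every $\delta>0$, then so can all 3-CNF formulas. By the sparsification lemma [16; 17], for every $\eta>0$ a 3-CNF formula is equivalent to a disjunction of at most $2^{\eta\nu}$ formulas on the same variables, with each variable in at most $B(\eta)$ clauses. This disjunction is computable in time $2^{\eta\nu}\nu^{O(1)}$, and its terms have no new satisfying assignments.

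**Lemma 8.** *Under Assumption 2, there are $\delta>0$ and $B\ge1$ with the following property. No bounded-error algorithm running in time $O(2^{\delta\nu})$ decides the satisfiability of 3-CNF formulas that have at most one satisfying assignment and in which each variable occurs in at most $B$ clauses.*
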